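\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\van}{\mathrm{van}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\CHM}{\mathrm{CHM}}
\newcommand{\alt}{\mathrm{alt}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\tr}{tr}

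\begin{document}

\title[The variational Hodge conjecture and the Lefschetz conjecture]{On the variational Hodge conjecture and the Lefschetz standard conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Grothendieck's variational Hodge conjecture over $\C$ implies the standard conjectures of Lefschetz and K\"unneth type for every smooth projective variety in positive characteristic, whether or not it lifts. In particular, the Hodge conjecture implies these two conjectures in all characteristics. The conclusion in positive characteristic also follows from the $p$-adic variational Hodge conjecture at a single prime. As applications, the complex variational conjecture implies the $p$-adic one for threefolds, and the Tate conjecture for abelian varieties over finitely generated fields of positive characteristic.

The proof uses one family of cycles only, the determinants of the cohomology of hypersurfaces. It combines a semistable degeneration of these hypersurfaces, a trace formula for generically defined correspondences, and a tensor power argument.
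\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper relates two conjectures of Grothendieck on the existence of algebraic cycles. The \emph{variational Hodge conjecture} (VHC) of \cite{Gro66} concerns a smooth projective morphism $f:\mathcal X\to S$ to a smooth connected quasi-projective scheme over $\C$. It predicts that a global section of $R^{2r}f_*\Q$ is algebraic on every fiber as soon as it is algebraic on one. The \emph{standard conjecture of Lefschetz type} \cite{Gro69} concerns a smooth projective variety $X$ of dimension $d$ over any algebraically closed field, with an ample class $L$:
\begin{quote}
$B(X)$: for each $j<d$, the inverse of $L^{d-j}:H^j(X)\xrightarrow{\sim}H^{2d-j}(X)$ is induced by a cycle with rational coefficients on $X\times X$.
\end{quote}
It implies the conjecture of K\"unneth type, that the projectors onto the groups $H^j(X)$ are algebraic. Over $\C$, the Hodge conjecture implies $B$, and $B$ for all varieties implies VHC \cite[Th\'eor\`eme 0.5]{And96}. In positive characteristic $B$ is open, even over $\overline{\F}_p$; see \cite{Mil22} for some of its consequences there.

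The $p$-adic VHC of Fontaine--Messing and Emerton (\cite{Eme97}, \cite[Conjecture 1.2]{BEK14}) concerns a smooth projective scheme $X$ over $W(\Bbbk)$, with $\Bbbk$ perfect and special fiber $X_1$. It predicts that if the crystalline Chern character of a class in $K_0(X_1)_\Q$ lies in $\bigoplus_rF^rH^{2r}_{\mathrm{dR}}$, then it is the Chern character of a class in $K_0(X)_\Q$. The deformation part of this problem is well understood, through the work of Bloch, Esnault and Kerz \cite{BEK14}, its extension \cite{AMMN22}, and Hu's obstruction theory over each $W_n(\Bbbk)$ \cite{Hu25}. What remains is algebraization. Our aim is to measure how much that step contains. We find that algebraizing one explicit family of classes produces the Lefschetz cycles on all varieties in all positive characteristics.

\subsection{Main results}

\begin{theorem}[= Theorem \ref{thm:main}]\label{thm:main-intro}
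Assume either VHC over $\C$, or the $p_0$-adic VHC over $W(\overline{\F}_{p_0})$ for one prime $p_0$. Let $X$ be a smooth projective variety over an algebraically closed field of any characteristic $p>0$. Then $B(X)$ holds, and the K\"unneth projectors of $X$ are algebraic, in $\ell$-adic cohomology for every $\ell\neq p$ and in crystalline cohomology.
\end{theorem}

The implications recalled above give the following consequence.

\begin{corollary}
If the Lefschetz standard conjecture holds over $\C$, then it holds over every algebraically closed field. In particular, the Hodge conjecture implies the standard conjectures of Lefschetz and K\"unneth type in every characteristic.
\end{corollary}

Maulik and Poonen deduced the complex VHC from the $p$-adic one \cite[Theorem 9.10]{MaP12}. The first part of the next result goes in the opposite direction.

\begin{theorem}[= Propositions \ref{prop:threefolds} and \ref{prop:tate}]\label{thm:applications}
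Assume VHC over $\C$. Then:
\begin{enumerate}[(i)]
\item the $p$-adic VHC holds for one-cycles, and it holds in full in relative dimension at most $3$;
\item the $\ell$-adic variational Tate conjecture holds in characteristic $p$;
\item the Tate conjecture holds for abelian varieties over finitely generated fields of characteristic $p$.
\end{enumerate}
\end{theorem}

\begin{remark}
These theorems are implications between open conjectures; we prove neither VHC nor $B$. The hypothesis enters in one place. Let $V\subset\PP^{n_1}\times\PP^{n_2}$ be a smooth complex hypersurface of even dimension and total Betti number $b$. The line $\det H^*(V)\subset H^*(V^b)$ is spanned by a Hodge class. We need only that this class is algebraic when $V$ has bidegree $(e,e)$, for infinitely many $e$.
\end{remark}

\subsection{Comparison with the work of Milne and Andr\'e}

Specialization of cycles carries $B$ from a variety in characteristic zero to its smooth reductions. This does not reach all varieties, since some are not even dominated by a variety that lifts \cite{vDB21}. The closest earlier results that we know concern abelian varieties. Milne showed that the Hodge conjecture for CM abelian varieties implies the Tate conjecture for abelian varieties over finite fields \cite{Mil99}, and the standard conjecture of Hodge type for abelian varieties in all characteristics \cite{Mil02}. A proof of his hypothesis was released by OpenAI in 2026; see the report \cite{Mil26}. These arguments depend on CM liftings. For arbitrary varieties, the known general result is that of Katz and Messing \cite{KaM74}: over $\overline{\F}_p$ the K\"unneth projectors are algebraic. We use it in an essential way.

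Our proof does not lift the given variety. It places the variety in the singular locus of a degenerate hypersurface, and lifts the nearby smooth hypersurfaces.

Several tools are borrowed. The description of cycles on powers of a generic zero locus is the spreading method of Voisin \cite{Voi13}, in the stratified form of Fu, Laterveer and Vial \cite{FLV19}. Hypersurfaces that contain a given subvariety and have quadratic singularities appear in the work of Thomas \cite{Tho05}. Limit motives are due to Ayoub \cite{Ayo07}, and we use them in the form given by Binda, Gallauer and Vezzani \cite{BGV23}. The passage from $\overline{\F}_p$ to larger fields follows the deformation principle of Abdulali and Andr\'e (\cite{Abd94}, \cite{And96}, \cite{And06}), with the two Lefschetz operators of de Cataldo and Migliorini \cite{dCM05} in place of positivity.

\subsection{Degenerating the determinant}

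Let $W\subset\PP^{n_1}$ be a variety over $\overline{\F}_p$, and let $A=W\times\PP^{n_2}$. A generic hypersurface $F=0$ containing $A$ is singular along a smooth subvariety $Z\subset A$. Consider the family $F+s^2G=0$ with $G$ generic. Only one piece of its limit motive depends on $G$, namely the motive of $Y=Z\cap\{G=0\}$. The determinant class changes sign under each Picard--Lefschetz reflection. Its limit must therefore contain every vanishing cycle of $Y$ as a wedge factor. From it we obtain an algebraic endomorphism $E$ of a tensor power $H^*(Y)^{\otimes\mu}$, of trace $1$, whose image has all but boundedly many factors in the vanishing cohomology.

\subsection{Counting tensor factors}

Partial traces of $E$ are cycles on small powers of the generic $Y$, so they are made of diagonals and cycles on powers of $A$. We first remove the part of $H^*(Y)$ that is already split off by correspondences on $A$. On what is left, only the diagonal contributes to traces, and the diagonal does not distinguish vanishing cohomology from the rest. This is compatible with the shape of $E$ only if no odd cohomology is left. We obtain a weak form of $B$, which loses two cohomological degrees. The loss is the same for every variety, so it disappears when we apply the result to all powers $X^k$.

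\subsection{Further problems}
\begin{enumerate}[(i)]
\item We do not know whether VHC implies $B$ over $\C$. Our argument needs the K\"unneth projectors of $A$ at the start.
\item We do not obtain the standard conjecture of Hodge type, nor the equality of homological and numerical equivalence.
\item It would be very interesting to construct the determinant cycles. For a Hodge generic hypersurface in projective space, the Hodge tensors of smaller degree are known to be algebraic; see \cite[Lemma 6.10]{BBU26}.
\end{enumerate}

\subsection{Organization of the paper}

In \S\ref{sec:corr} we prove two lemmas on correspondences. In \S\ref{sec:det} we deduce the algebraicity of determinants from either variational conjecture. In \S\ref{sec:degeneration} we construct the degeneration and the endomorphism $E$. In \S\ref{sec:finite} we prove $B$ over $\overline{\F}_p$, and in \S\ref{sec:fields} over all algebraically closed fields of characteristic $p$. Theorem \ref{thm:applications} is proved in \S\ref{sec:consequences}.

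\subsection{Notations and conventions}
\begin{enumerate}[(i)]
\item A \emph{variety} is smooth, projective and geometrically connected. We fix primes $\ell\ne p$ and put $\F=\overline{\F}_p$. For $X$ over a field containing $\F$, we write $H^*(X)$ for the $\Q_\ell$-cohomology of $X$ over an algebraic closure, and we omit Tate twists in cohomology.
\item An $\ell$-adic class or correspondence is \emph{algebraic} if it is a $\Q_\ell$-linear combination of cycle classes. A \emph{rational cycle} is a cycle with coefficients in $\Q$.
\item Cohomology is regarded as a super vector space, with supertrace $\str$ and superdimension $\sdim$. Permutations act on $H^*(X)^{\otimes r}=H^*(X^r)$ geometrically, hence with Koszul signs. We put $\alt_r=\frac1{r!}\sum_\sigma\operatorname{sgn}(\sigma)\sigma$ and denote its image by $\bigwedge^r$. On a purely odd space, $\bigwedge^r$ is the ordinary symmetric power.
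\item $\CHM(\kappa)$ is the category of Chow motives over $\kappa$ with rational coefficients, and $h(X)$ is contravariant in $X$. Homological and numerical motives have coefficients in $\Q_\ell$.
\end{enumerate}

\section{Algebraic correspondences}\label{sec:corr}

The first lemma allows us to work with one prime $\ell$ and with coefficients in $\Q_\ell$. It is a variant of \cite[Theorem 2.9]{Kle68}.

\begin{lemma}\label{lem:criterion}
Let $X$ be a variety of dimension $d$ over an algebraically closed field of characteristic $p$. Suppose that for each $j<d$ some algebraic correspondence induces an isomorphism $H^{2d-j}(X)\to H^j(X)$. Let $H'$ be $\ell'$-adic cohomology for a prime $\ell'\neq p$, or rational crystalline cohomology. Then $B(X)$ holds in $H'$ for every ample class $L$, and the K\"unneth projectors of $H'$ are induced by rational cycles.
\end{lemma}

\begin{proof}
Invertibility is a Zariski open condition on the coefficients. So we may take the given correspondence to be a rational cycle $\nu_j$ of codimension $j$. The theories $H$ and $H'$ have the same Betti numbers, by \cite{KaM74} and specialization.

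By induction on $j<d$ we construct a rational cycle $p_j'$ that induces the $j$-th K\"unneth projector of $H'$, and whose numerical class does not depend on $H'$. Put
\[
p'=1-\sum_{a<j}p'_a,\qquad u=p'\circ\nu_j\circ{}^tp'\circ L^{d-j}.
\]
For degree reasons $u$ acts by zero on $H'^a(X)$ for $a\neq j$, and by $\nu_jL^{d-j}$ on $H'^j(X)$. Thus the traces of the powers of $\nu_jL^{d-j}$ on $H'^j(X)$ are, up to sign, intersection numbers, and they do not depend on $H'$. Its characteristic polynomial is therefore rational and independent of $H'$. Taking $H'=H$ shows that the constant term is nonzero. By Cayley--Hamilton there is a polynomial $\varphi$ over $\Q$, independent of $H'$, such that $\varphi(u)\nu_j$ inverts $L^{d-j}$ on $H'^j(X)$. Take $p_j'=\varphi(u)u$. The projectors in degrees above $d$ are the transposes, and the middle one is the complement of the others.
\end{proof}

We use Jannsen's theorem \cite{Jan92} that numerical motives form a semisimple abelian category. Over $\F$ the K\"unneth projectors are algebraic \cite{KaM74}. After the usual change of sign in the commutativity constraint, this category is then Tannakian, and the rank of $h^j(X)$ is $\dim H^j(X)$ \cite[Corollary 2]{Jan92}.

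\begin{lemma}\label{lem:inverse}
Let $q$ be an algebraic correspondence of degree $2a$ on a variety over $\F$. There is an algebraic correspondence $\gamma$ of degree $-2a$ such that $\gamma q\gamma=\gamma$ in cohomology and $q-q\gamma q$ is numerically trivial.
\end{lemma}

\begin{proof}
Write $\equiv$ for numerical equivalence. By semisimplicity there is $\gamma_1$ with $q\gamma_1q\equiv q$. Then $\phi=\gamma_1q$ satisfies $\phi^2\equiv\phi$. Let $\phi'$ be zero on the generalized kernel of $\phi$ in cohomology, and inverse to $\phi$ on the complementary Fitting summand. It is a polynomial in $\phi$, hence algebraic. We have $\phi'\phi\phi'=\phi'$, and $\phi'\phi\equiv\phi'\phi^{n+1}=\phi^n\equiv\phi$ for large $n$. So $\gamma=\phi'\gamma_1$ has both properties.
\end{proof}

\section{Determinant classes of hypersurfaces}\label{sec:det}

Let $V\subset\PP^{n_1}\times\PP^{n_2}$ be a smooth hypersurface of bidegree $(e,e)$ and even dimension $n$, where $n_1,n_2\geq1$. It has no odd cohomology. With $b=\dim H^*(V)$, we have a line
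\[
\det H^*(V)=\textstyle\bigwedge^bH^*(V)\subset H^{nb}(V^b),
\]
on which the intersection pairing is nondegenerate.

\begin{definition}
We say that $\Det(e)$ holds if this line is spanned by the class of a rational cycle, for all such $n_1,n_2$ and all such $V$ over $\C$.
\end{definition}

\begin{lemma}\label{lem:special}
Let $e$ be odd, and let the base field be $\C$, or $\overline{\F}_{p_0}$ with $p_0\nmid e$. Let $(c_{ij})$ be a matrix all of whose minors are nonzero. Then $V^0=\{\sum c_{ij}x_i^ey_j^e=0\}$ is smooth. If its dimension is even, then its determinant line in Betti, respectively crystalline, cohomology is spanned by a rational cycle.
\end{lemma}

\begin{proof}
At a singular point $(x,y)$, the submatrix indexed by the supports of $x$ and $y$ would have both a left and a right kernel. This is impossible, since it has maximal rank.

The group $\mu_e^{n_1}\times\mu_e^{n_2}$ acts on $V^0$. The quotient $\{\sum c_{ij}x_iy_j=0\}$ is a projective bundle over the smaller factor. Hence the invariant cohomology has a basis of cycle classes. Let $H_1$ be its orthogonal complement. As $e$ is odd, no nontrivial character of the group equals its inverse. For general rational numbers $a_g$, the correspondence $J=\sum a_g(g-g^{-1})$ is therefore invertible on $H_1$. It is skew-adjoint and kills the invariants. So its class is a nondegenerate element of $\bigwedge^2H_1$, whose top exterior power spans $\det H_1$. Take the wedge product of this power with the basis of the invariants.
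\end{proof}

\begin{proposition}\label{prop:det}
VHC implies $\Det(e)$ for all odd $e$. The $p_0$-adic VHC over $W(\overline{\F}_{p_0})$ implies $\Det(e)$ for all $e$ prime to $2p_0$.
\end{proposition}

\begin{proof}
Monodromy preserves the intersection pairing, so it acts on the determinant line by $\pm1$. A generator of this line is thus a global section over a connected cover, of degree at most two, of the space of smooth hypersurfaces. It is algebraic at $V^0$, and VHC gives the first assertion.

For the second, lift $V^0$ to a hypersurface $V$ over $W(\overline{\F}_{p_0})$ whose coefficients are algebraically independent over $\Q$. The crystalline determinant line of $V^0$ corresponds to the de Rham determinant line of $V$. By Serre duality, the latter lies in $F^{nb/2}$. The conjecture for $V^b$ shows that it is spanned by a rational cycle. After embedding the fraction field in $\C$, we obtain the assertion for the geometric generic hypersurface. It follows for all smooth hypersurfaces by specialization.
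\end{proof}

\begin{lemma}\label{lem:summand}
Assume $\Det(e)$. Let $V$ be a hypersurface as above over a field $K\supset\F$, and let $\varepsilon$ be the character of the Galois group of $K$ on $\det H^*(V)$. Then $\varepsilon^2=1$, and the Artin motive of $\varepsilon$ is a direct summand of $\big(\bigwedge^bh(V)\big)(nb/2)$ in $\CHM(K)$.
\end{lemma}

\begin{proof}
The Galois group preserves the pairing, so $\varepsilon^2=1$. Lift the equation of $V$ to $W(\overline K)$. By the Lefschetz principle and specialization, a rational cycle $z$ on $V^b_{\overline K}$ spans the determinant line. Apply $\alt_b$ to $z$, and project it to the $\varepsilon$-eigenspace of the Galois action on the Chow group. This does not change its cohomology class. Now $z$ is a morphism $\varepsilon\to(\bigwedge^bh(V))(nb/2)$. Its composite with its transpose is the nonzero number $z\cdot z$.
\end{proof}

\section{A semistable degeneration of hypersurfaces}\label{sec:degeneration}

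Throughout \S\S\ref{sec:degeneration}--\ref{sec:finite} we assume $\Det(e)$ for infinitely many $e$.

\subsection{A generic zero locus}

\begin{construction}\label{cons:setup}
Let $W$ be a variety over $\F$, let $j\geq1$ be odd, and put $i=j+1$. Embed $W$ in $\PP^{n_1}$ with codimension $c\geq\max(2,\dim W)$. Put
\[
n_2=i+1+c-\dim W,\qquad A=W\times\PP^{n_2}\subset P=\PP^{n_1}\times\PP^{n_2},\qquad \beta=\dim H^*(A).
\]
Then $\dim A=i+1+c$ and $\dim P=i+1+2c$. Write $\OO(e)=\OO(e,e)$. Let $\mathcal I$ be the ideal of $A$, and let $\mathcal N^\vee=\mathcal I/\mathcal I^2$.

Let $(F,G)$ be the generic point of the affine space $\mathbf S=H^0(P,\mathcal I(e))\oplus H^0(P,\OO(e))$, and let $k_0=\F(\mathbf S)$. It gives a section $(dF,G)$ of the bundle $\mathcal E=\mathcal N^\vee(e)\oplus\OO_A(e)$ on $A_{k_0}$. Define
\[
Z=\{dF=0\}\subset A,\qquad Y=Z\cap\{G=0\},\qquad \iota:Y\hookrightarrow A,\qquad H=H^*(Y).
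\]
Let $k_1$ be the algebraic closure of the field of definition of $F$. Let $\kappa$ be the perfect closure of $k_1(G)$, and let $\Gamma$ be the absolute Galois group of $\kappa$.
\end{construction}

Note that $\beta$ does not depend on $e$.

\begin{lemma}\label{lem:Y}
For all large $e$ the following hold.
\begin{enumerate}[(i)]
\item $\mathbf S$ surjects onto the sum of the fibers of $\mathcal E$ at any $2\beta+2$ or fewer distinct geometric points. The schemes $Z$ and $Y$ are smooth of dimensions $i+1$ and $i$, and $\{F=0\}$ is smooth outside $Z$.
\item $\iota^*$ is injective in degrees $\le i$. There is an orthogonal decomposition $H=H_\inv\oplus H_\van$, where $H_\inv$ is the image of $\iota^*$ and $0\neq H_\van\subset H^i(Y)$.
\item $\Gamma$ acts trivially on $H_\inv$. The space $H_\van$ is spanned by non-isotropic vectors whose reflections lie in the image of $\Gamma$.
\end{enumerate}
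\end{lemma}

\begin{proof}
For large $e$ the map $\mathbf S\to H^0(A,\mathcal E)$ is onto, and the sheaves $\mathcal I(e-2\beta-1)$ and $\mathcal N^\vee(e-2\beta-1)$ are globally generated. So the sections separate the required points and generate first-order jets, and (i) follows from Bertini's theorem.

The bundle $\mathcal N^\vee(e)$ is ample. The complement of the divisor defined by $dF$ in its projectivization is affine, and it is a bundle of affine $(c-1)$-spaces over $A\setminus Z$. By Artin vanishing, $H^a_c(A\setminus Z)=0$ for $a\leq i+1$. Hence $H^a(A)\cong H^a(Z)$ for $a\le i$. By the weak and hard Lefschetz theorems for $Y\subset Z$, the map $\iota^*$ is injective in these degrees, and $H^*(A)$ and $H^*(Z)$ have the same image in $H$.

Now $Y$ is the generic hyperplane section of $Z_{k_1}$ in a Veronese embedding, and its dimension is even. The decomposition in (ii) and the assertion (iii) are the theory of Lefschetz pencils, with the vanishing cycles as the spanning vectors. See \cite[Exp.~XVII, XVIII]{SGA7} and \cite[\S\S4.1--4.3]{Del80}, which include $p=2$. Finally, $\chi(Y)=\int_Ac_i(T_A-\mathcal E)\,c_{c+1}(\mathcal E)$ is a nonconstant polynomial in $e$, while $\dim H_\inv\le\beta$. So $H_\van\neq0$ for large $e$.
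\end{proof}

Fix such an $e$ for which $\Det(e)$ holds, and put $m=\dim H_\van$. The operator $q=\iota_*\iota^*$ is the cup product with $c_{c+1}(\mathcal E)$. Choose $\gamma$ for $q$ as in Lemma \ref{lem:inverse}, and put
\begin{equation}\label{eq:pi}
R=q-q\gamma q,\qquad \pi=1-\iota^*\gamma\iota_*,\qquad\text{so that}\qquad \pi\iota^*=\iota^*(1-\gamma q).
\end{equation}
Then $R$ is numerically trivial, and $\pi$ is an algebraic projector of degree zero on $Y$, defined over $k_0$. The image of $1-\pi$ lies in $H_\inv$. Since $\iota_*$ kills $H_\van$, the image of $\pi$ is
\[
N=H_\van\oplus I,\qquad\text{where } I=\pi(H_\inv)\subset H_\inv.
\]
We also write $N$ for the homological motive $(Y,\pi)$.

\subsection{The semistable model}

Let $K=\kappa((s))$ and $V=\{F+s^2G=0\}\subset P_K$. This hypersurface has even dimension $n=i+2c$. It is smooth because $G$ is generic. We call a motive over $\kappa$ \emph{constant} if $\Gamma$ acts trivially on its cohomology. Motives defined over $k_1$ are constant.

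\begin{lemma}\label{lem:model}
The variety $V$ has a projective strictly semistable model over $\kappa[[s]]$ whose special fiber has two smooth components $V_1$ and $Q$. The varieties $V_1$ and $D=V_1\cap Q$ are defined over $k_1$. The motive $h(Q)$ is the direct sum of $h(Y)(-c)$ and a constant motive.
\end{lemma}

\begin{proof}
Take the strict transform of $\{F+s^2G=0\}$ in the blow-up of $P_{\kappa[[s]]}$ along $Z\times\{0\}$. Away from the center the family is smooth. Near a point of $Z$, write $\mathcal I=(x_1,\dots,x_c)$ and $F=\sum x_ay_a$. Then $Z=\{x=y=0\}$, so the $x_a$ and $y_a$ are part of a system of coordinates.

In the chart $x=sx'$, $y=sy'$, the equation is $\sum x'_ay'_a+G=0$. Its fiber at $s=0$ is smooth, because $Y$ is smooth. In the chart where $x_1$ generates the exceptional ideal, we have $s=x_1s'$ and the equation
\[
y_1'+\sum_{a\geq2}x_a'y_a'+s'^2G=0.
\]
Its derivative in $y_1'$ is a unit along the special fiber, so $x_1$ and $s'$ are part of a system of coordinates on the model. The other charts are of the same form. Thus the model is strictly semistable. One component $V_1$ is the blow-up of $\{F=0\}$ along $Z$. The other is
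\[
Q=\Big\{\sum x_ay_a+s^2G=0\Big\}\subset\PP(N_{Z/P}\oplus\OO),
\]
where $(x,y,s)$ now denote coordinates on the fibers. Their intersection $D$ is given by $s=0$. Neither $V_1$ nor $D$ involves $G$.

Let $U=N_{Z/A}\subset N_{Z/P}$ be the subbundle $x=0$. Filter $Q$ by the closed subsets $\{x=s=0\}\subset\{x=0\}$. The first stratum is $\PP(U)$. The second is the vector bundle $U|_Y$, of codimension $c$ in $Q$. The third is a bundle of affine spaces over $\PP(N_{Z/P}/U)$. The decomposition of the motive of a relative cellular variety \cite[Theorem 7.2]{CGM05} gives the last assertion.
\end{proof}

\subsection{The limit of the determinant class}

We recall the properties of limit motives that we need.

\begin{theorem}[Ayoub; Binda--Gallauer--Vezzani]\label{thm:limit}
Let $\kappa$ be perfect and $K=\kappa((s))$. There are a full subcategory $\mathcal C\subset\CHM(K)$, stable under tensor products and direct summands, and a $\Q$-linear symmetric monoidal functor $\Phi:\mathcal C\to K^b(\CHM(\kappa))$ with the following properties.
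\begin{enumerate}[(i)]
\item For $M\in\CHM(\kappa)$ we have $M_K\in\mathcal C$ and $\Phi(M_K)\cong M$.
\item Suppose that $V$ has a projective strictly semistable model whose special fiber consists of two smooth components $V_1,V_2$ meeting in $D$. Then $h(V)\in\mathcal C$, and $\Phi(h(V))$ is isomorphic to a complex
\[
h(D)(-1)\longrightarrow h(V_1)\oplus h(V_2)\longrightarrow h(D)
\]
in degrees $-1,0,1$.
\end{enumerate}
\end{theorem}

Here $\mathcal C$ consists of the motives whose analytification lies in the category generated by motives of good reduction. The functor $\Phi$ is the monoidal nearby motive functor of \cite[\S4]{BGV23}, followed by Bondarko's weight complex \cite{Bon10}, which is symmetric monoidal by \cite{Aok20}. The complex in (ii) is computed, in the dual convention, at the end of \cite[\S4]{BGV23}. See also \cite[\S3.3]{Ayo07} for nearby motives of semistable schemes.

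\begin{proposition}\label{prop:E}
There are an integer $\mu\geq m$ and an endomorphism $E$ of $H^{\otimes\mu}$ of degree zero, algebraic over $k_0$, such that:
\begin{enumerate}[(i)]
\item $E=\alt_\mu\,\pi^{\otimes\mu}\,E\,\pi^{\otimes\mu}\,\alt_\mu$;
\item $\str E=1$;
\item the image of $E$ lies in $\det(H_\van)\wedge\bigwedge^{\mu-m}I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varepsilon$ be the character of Lemma \ref{lem:summand} for $V$. Consider the weight spectral sequence \cite{RaZ82} of the model in Lemma \ref{lem:model}. It shows that $\varepsilon$ is unramified, and that as a character of $\Gamma$ it is the alternating product of the determinants of the $E_1$-terms. The group $\Gamma$ acts trivially on these terms, except on one copy of $H_\van$ in $H^*(Q)$. Hence $\varepsilon=\det(H_\van)$.

Apply $\Phi$ to Lemma \ref{lem:summand}, and pass to homological motives over $\kappa$. We find that $\varepsilon$ is a retract, up to homotopy, of $(\bigwedge^bC^\bullet)(nb/2)$, where $C^\bullet$ is the complex of Theorem \ref{thm:limit}(ii). Since $\varepsilon$ is concentrated in degree zero, it is a retract of the term of degree zero.

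By Lemma \ref{lem:model}, the graded object underlying $C^\bullet$ is the sum of constant motives and one copy of $N(-c)$ in degree zero. So that term is a finite sum $\bigoplus_\mu\bigwedge^\mu N\otimes M_\mu$ with all $M_\mu$ constant. As $\operatorname{End}(\varepsilon)$ is a field, for some $\mu$ there are morphisms
\[
\varepsilon\xrightarrow{\ u\ }{\textstyle\bigwedge^\mu N}\otimes M_\mu\xrightarrow{\ v\ }\varepsilon,\qquad vu=1.
\]
Let $E$ be the partial trace of $uv$ over $M_\mu$. It is algebraic over $\kappa$, and it satisfies (i) and (ii).

Since $M_\mu$ is constant, $\Gamma$ acts through $\varepsilon$ on every vector $\omega$ in the image of $E$. Let $\delta$ be one of the vectors of Lemma \ref{lem:Y}(iii). The reflection in $\delta$ sends $\omega$ to $-\omega$. Using $N=\Q_\ell\delta\oplus\delta^\perp$, we see that $\delta\wedge\omega=0$. These vectors span $H_\van$, so $\omega$ is divisible by $\det(H_\van)$. This proves (iii) and $\mu\geq m$.

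Finally, $E$ is algebraic over a finite extension of $k_0$. The Galois group of $k_0$ preserves $H_\inv$, $H_\van$ and $\pi$. Hence the average of the conjugates of $E$ still satisfies (i)--(iii). It is algebraic over $k_0$, because purely inseparable extensions do not change rational Chow groups.
\end{proof}

\section{The Lefschetz conjecture over finite fields}\label{sec:finite}

\subsection{Generically defined correspondences}

For a partition $\mathcal P$ of $\{1,\dots,k\}$, let $\Delta_{\mathcal P}:Y^{\mathcal P}\to Y^k$ be the corresponding diagonal.

\begin{lemma}\label{lem:franchetta}
For $k\leq2\beta+2$, the Chow group of $Y^k$ over $k_0$ is spanned by the classes $\Delta_{\mathcal P*}(\alpha|_{Y^{\mathcal P}})$, with $\alpha\in\CH^*(A^{\mathcal P})$.
\end{lemma}

\begin{proof}
Let $A^\circ_{\mathcal P}\subset A^{\mathcal P}$ and $Y^\circ_{\mathcal P}\subset Y^{\mathcal P}$ be the loci of distinct points. Consider the scheme of pairs in $\mathbf S\times A^\circ_{\mathcal P}$ such that the section vanishes at the points. By Lemma \ref{lem:Y}(i) it is a vector bundle over $A^\circ_{\mathcal P}$. Its generic fiber over $\mathbf S$ is $Y^\circ_{\mathcal P}$. By homotopy invariance and localization, $\CH^*(A^{\mathcal P})\to\CH^*(Y^\circ_{\mathcal P})$ is onto. The $Y^\circ_{\mathcal P}$ stratify $Y^k$, and we conclude by localization.
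\end{proof}

We call an endomorphism $\theta$ of $H$ \emph{admissible} if it has degree zero and $\theta\iota^*=\iota^*\theta_A$ for some algebraic correspondence $\theta_A$ on $A$. We do not require $\theta$ itself to be algebraic. We shall use three examples: the identity; the projector $\theta_\van$ onto $H_\van$, for which $\theta_A=0$; and the projector $\theta_j$ onto $H^j(Y)$, which is admissible by the theorem of Katz and Messing for $A$.

\begin{lemma}\label{lem:trace}
Let $1\le r\leq\beta+1$. Let $T$ be an endomorphism of $H^{\otimes r}$ of degree zero that is algebraic over $k_0$. There is a constant $c(T)\in\Q_\ell$ such that, for all admissible $\theta$,
\[
\str\big(T\circ\alt_r\circ(\pi\theta)^{\otimes r}\big)=c(T)\cdot\str\big({\textstyle\bigwedge^r}(\pi\theta)\big).
\]
\end{lemma}

\begin{proof}
Put $\vartheta=\pi\theta$ and $\vartheta_A=(1-\gamma q)\theta_A$. By \eqref{eq:pi},
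\begin{equation}\label{eq:vartheta}
\vartheta\iota^*=\iota^*\vartheta_A,\qquad q\vartheta_A=R\theta_A.
\end{equation}
By Lemma \ref{lem:franchetta} we may assume $T=\Delta_{\mathcal P*}(\alpha|_{Y^{\mathcal P}})$, where $\mathcal P$ is a partition of the $r$ inputs and $r$ outputs, and $\alpha$ is homogeneous.

\smallskip
\noindent\textbf{Step 1: The shape of $\mathcal P$.}
Composing $T$ on either side with a permutation multiplies the left-hand side by its sign. If a block contains two inputs or two outputs, then $T$ is fixed by a transposition, and the left-hand side is zero. Otherwise we may assume that the $a$-th input and the $a$-th output form a block for $a\leq r_0$, and that all other blocks are singletons. If $r_0=r$, then $T$ is the cup product with a class of degree zero. It is then a scalar, and the formula holds.

Assume $r_0<r$. We show that $\str(T\sigma\vartheta^{\otimes r})=0$ for every permutation $\sigma$. The K\"unneth expansion of $\alpha$ writes $T$ as a sum of tensors $T_1\otimes\dots\otimes T_r$ of the following form. For $a\le r_0$, the operator $T_a$ is the cup product with $\iota^*\alpha_a$, where $\alpha_a\in H^*(A)$. For $a>r_0$, we have $T_a=\iota^*\alpha_a\iota_*$, where $\alpha_a\in H^*(A\times A)=\operatorname{End}H^*(A)$. In both cases $T_a\iota^*=\iota^*T^A_a$. Here $T_a^A$ is the cup product with $\alpha_a$ in the first case, and $T_a^A=\alpha_aq$ in the second.

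\smallskip
\noindent\textbf{Step 2: Moving the trace to $A$.}
For each such tensor, the supertrace is, up to the Koszul sign, a product over the cycles of $\sigma$ of factors $\str(T_{a_1}\vartheta\cdots T_{a_l}\vartheta)$.

Suppose that all indices of a cycle are $\le r_0$. As $\vartheta$ preserves degrees, the factor vanishes unless all the $\alpha_a$ in the cycle have degree zero. In that case it is $\str(\vartheta^l)$ times their product.

For any other cycle we may take $a_1>r_0$. The cyclic property of the trace and \eqref{eq:vartheta} give
\[
\str(T_{a_1}\vartheta\cdots T_{a_l}\vartheta)
=\str(\alpha_{a_1}\iota_*\vartheta\,T_{a_2}\vartheta\cdots T_{a_l}\vartheta\,\iota^*)
=\str(T^A_{a_1}\vartheta_A\cdots T^A_{a_l}\vartheta_A).
\]

\smallskip
\noindent\textbf{Step 3: Numerical triviality.}
Let $J$ be the union of the cycles of the second kind. It contains $r$. Restrict $\alpha$ to a point in each factor whose index is not in $J$. Let $T^A=\sum\bigotimes_{a\in J}T^A_a$ be the operator on $H^*(A^J)$ formed from this restriction. By Step 2, $\str(T\sigma\vartheta^{\otimes r})$ is a scalar multiple of
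\[
\str\big(T^A\circ\vartheta_A^{\otimes J}\circ\sigma|_J\big).
\]
Since $\alpha$ is algebraic, $T^A=T'\circ(1\otimes\dots\otimes1\otimes q)$ for an algebraic correspondence $T'$. By \eqref{eq:vartheta}, the displayed operator is a composite of algebraic correspondences, one of which is $1\otimes\dots\otimes1\otimes R$. So it is numerically trivial. Its supertrace is its intersection number with the diagonal, which is zero.
\end{proof}

\subsection{The partial traces of the determinant}

\begin{proposition}\label{prop:weak}
Let $W$ be a variety over $\F$, and let $j$ be odd. Then the homological motive $h^j(W)$ is a direct summand of $\bigoplus_{u\geq0}h^{j+2-2u}(W)^\vee(u-j-1)$.
\end{proposition}

\begin{proof}
Use Construction \ref{cons:setup} and Proposition \ref{prop:E}. For $1\le r\leq\mu$, let $E_r$ be the partial trace of $E$ over the last $\mu-r$ factors. It is algebraic over $k_0$, and $E_r=E_r\,\alt_r\,\pi^{\otimes r}$. If also $r\leq\beta+1$, then Lemma \ref{lem:trace} gives a constant $c_r$ with
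\begin{equation}\label{eq:key}
\str\big(E\circ(\theta^{\otimes r}\otimes1^{\otimes(\mu-r)})\big)=c_r\cdot\str\big({\textstyle\bigwedge^r}(\pi\theta)\big)
\end{equation}
for all admissible $\theta$.

First take $r=1$. For $\theta=1$ we get $1=c_1\sdim N$. Next consider the $\mu$ operators given by $\theta_\van$ on a single factor. Their sum acts by $m$ on the image of $E$, by Proposition \ref{prop:E}(iii). Their composites with $E$ have equal supertraces, since $E$ commutes with permutations. So for $\theta=\theta_\van$ we get $m/\mu=c_1m$. As $m>0$, it follows that $\mu=\sdim N$. Therefore
\[
0\leq\mu-m=\sdim I\leq\beta.
\]

This bound allows us to take $r=\mu-m+1$ in \eqref{eq:key}. For $\theta=1$ the left-hand side is $1$, so $c_r\neq0$. Now take $\theta=\theta_j$, which kills $H_\van$. The image of $E$ lies in the span of tensors with only $r-1$ factors outside $H_\van$. So the left-hand side is zero. On the right, $\pi\theta_j$ is the projector onto $N^j=N\cap H^j(Y)$, which is purely odd. Hence
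\[
0=c_r\cdot(-1)^r\dim\operatorname{Sym}^r(N^j),
\]
and $N^j=0$.

By \eqref{eq:pi} and the injectivity of $\iota^*$ in degree $j$, we get $\gamma q=1$ on $H^j(A)$. Thus $h^j(A)$ is a direct summand of $h^{j+2c+2}(A)(c+1)$. Since $\dim A=j+2+c$, this motive is $h^{j+2}(A)^\vee(-j-1)$. The proposition follows from $A=W\times\PP^{n_2}$.
\end{proof}

\subsection{Tensor powers remove the loss}

\begin{theorem}\label{thm:finite}
If $\Det(e)$ holds for infinitely many $e$, then $B(X)$ holds for every variety $X$ over $\F$.
\end{theorem}

\begin{proof}
Let $d=\dim X$, and let $C$ be an elliptic curve over $\F$. Consider the Tannakian category of numerical motives generated by $h(X)$ and $h(C)$. Choose a fiber functor over $\overline{\Q}_\ell\cong\C$. Let $\mathsf G$ be its group, and let $\mathsf G^1$ be the kernel of the character of the Tate motive.

Fix a cocharacter $\lambda$ of $\mathsf G^1$. For real numbers $z>0$ and $0<t<1$, and a variety $W$ whose motive lies in our category, put
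\[
P_W(t,z)=\sum_j\tr\big(\lambda(z)\mid h^j(W)\big)\,t^j.
\]
This is multiplicative in $W$. The trace of $\lambda(z)$ on any object is nonnegative and is unchanged by Tate twists. So Proposition \ref{prop:weak} gives, for odd $j$,
\[
\tr\big(\lambda(z)\mid h^j(W)\big)\leq\sum_{u\geq0}\tr\big(\lambda(z^{-1})\mid h^{j+2-2u}(W)\big).
\]
Multiply by $t^j$ and sum over odd $j$. The part of $P_W$ of odd degree in $t$ then satisfies
\[
P_W^{\mathrm{odd}}(t,z)\leq\frac{P_W(t,z^{-1})}{t^2(1-t^2)}.
\]
Take $W=X^k\times C$. Both the even and the odd part of $P_C$ are positive, so $P_W^{\mathrm{odd}}\geq\min(P_C^{\mathrm{even}},P_C^{\mathrm{odd}})\,P_X^k$. Hence $P_X(t,z)^k\leq\mathrm{const}\cdot P_X(t,z^{-1})^k$, with a constant independent of $k$. Letting $k\to\infty$, and then exchanging $z$ and $z^{-1}$, we obtain
\[
P_X(t,z)=P_X(t,z^{-1}).
\]
Compare the coefficients of $t^j$ and differentiate at $z=1$. This shows that the character $\det h^j(X)$ is trivial on $\lambda$, for every $j$. As $\lambda$ is arbitrary, this character is trivial on the identity component of $\mathsf G^1$. So some power of $\det h^j(X)$ is a power of the Tate motive.

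Fix $j<d$, and consider the homological motive
\[
M=\det\big(h^{2d-j}(X)(d-j)\big)\otimes\det\big(h^j(X)\big)^{-1}.
\]
It has rank one and weight zero. We have shown that $M^{\otimes k}\cong\mathbf 1$ modulo numerical equivalence, for some $k\geq1$. Modulo homological equivalence, $\operatorname{Hom}(\mathbf 1,M^{\otimes k})$ has dimension at most one. By the hard Lefschetz theorem it is spanned by $\det(L^{d-j})^{\otimes k}$. It surjects onto the numerical Hom group, which is nonzero. Therefore $\det(L^{d-j})$ is numerically nonzero, and $L^{d-j}:h^j(X)\to h^{2d-j}(X)(d-j)$ is an isomorphism of numerical motives.

Lift its inverse to a homological morphism $\nu$. The endomorphism $\nu L^{d-j}-1$ of $h^j(X)$ is numerically trivial. All its powers have trace zero on $H^j(X)$, so it is nilpotent. Thus $\nu:H^{2d-j}(X)\to H^j(X)$ is an isomorphism, and Lemma \ref{lem:criterion} applies.
\end{proof}

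\section{From finite fields to arbitrary fields}\label{sec:fields}

In this section $\Bbbk$ is an algebraically closed field of characteristic $p$.

\subsection{The class of a fiber}

\begin{lemma}\label{lem:eta}
Let $f:W\to S$ be a surjective morphism of varieties over $\Bbbk$, where $S$ is a curve. Let $\eta$ be the cup product with the class of a fiber.
\begin{enumerate}[(i)]
\item Restriction to the geometric generic fiber has kernel $\ker\eta$. Its image is the space of monodromy invariants.
\item If $B(W)$ holds, then $\eta\gamma\eta=\eta$ for some algebraic correspondence $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=\dim W$. We use the decomposition theorem and the relative hard Lefschetz theorem \cite[\S\S5.4, 6.1, 6.2]{BBD82}. Write $Rf_*\Q_\ell[w]\cong\bigoplus_b\mathcal P_b[-b]$, with semisimple perverse sheaves $\mathcal P_b$ on $S$. Then
\[
H^*(W)=\bigoplus H^{a,b},\qquad H^{a,b}=H^a(S,\mathcal P_b)\subset H^{w+a+b}(W),\qquad a\in\{-1,0,1\}.
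\]
Only the constant summands of $\mathcal P_b$ contribute for $a=\pm1$. So $\eta$ maps $H^{-1,b}$ isomorphically onto $H^{1,b}$, and it kills $H^{a,b}$ for $a\geq0$. The generic stalk of $\mathcal P_b$ lies in degree $-1$, and its invariants are $H^{-1,b}$. This proves (i).

Let $L$ be ample. We have $L=L_0+L_1+L_2$, where $L_u$ has bidegree $(u,2-u)$. The operator $L_0$ commutes with $\eta$, and $L_0^b:H^{a,-b}\to H^{a,b}$ is an isomorphism. Thus $\eta$ and $L_0$ extend to commuting $\mathfrak{sl}_2$-triples, with lowering operators $\Lambda_\eta$ and $\Lambda_0$.

For an operator $T$ of degree two that satisfies hard Lefschetz on $H^*(W)$, let $\Lambda(T)$ be its lowering operator. It is a regular function of $T$. Let $g_t$ act by $t^a$ on $H^{a,b}$, and put
\[
T_t=g_t^{-1}(L+t^2\eta)g_t=L_0+\eta+t^{-1}L_1+t^{-2}L_2.
\]
Since $\eta g_t=t^{-1}\eta=g_t^{-1}\eta$, we have
\[
\eta\,\Lambda(T_t)\,\eta=t^2\,\eta\,\Lambda(L+t^2\eta)\,\eta.
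\]
For every positive integer $t$ the class $L+t^2\eta$ is ample. By Lemma \ref{lem:criterion} and \cite[Proposition 2.3]{Kle68}, its lowering operator lies in the space $\mathcal A$ of algebraic correspondences. So the rational function $t\mapsto\eta\Lambda(T_t)\eta$ takes its values in the linear subspace $\eta\mathcal A\eta$. It is regular at $t=\infty$, with value $\eta(\Lambda_0+\Lambda_\eta)\eta=\eta$.
\end{proof}

\begin{proposition}\label{prop:transport}
Assume that $B$ holds for all varieties over $\Bbbk$. Let $f:\mathcal X\to U$ be a smooth projective morphism with connected fibers, where $U$ is a smooth connected curve over $\Bbbk$, not necessarily complete. Let $\xi\in H^0(U,R^{2r}f_*\Q_\ell)$. If $\xi_s$ is algebraic for some $s\in U(\Bbbk)$, then $\xi$ is algebraic on the geometric generic fiber, and hence on all geometric fibers.
\end{proposition}

\begin{proof}
Let $S$ be the completion of $U$. By de Jong's theorem \cite[Theorem 4.1]{dJo96}, a projective closure of $\mathcal X$ over $S$ has an alteration by a smooth projective variety $W$. Let $g:W_U\to\mathcal X$ be the induced map. By Lemma \ref{lem:eta}(i), some $x\in H^{2r}(W)$ restricts to $g^*\xi$ on the geometric generic fiber.

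We can choose $x$ so that it also restricts to $g^*\xi_s$ on $W_s$, even if this fiber is singular. Indeed, by the decomposition theorem the $2r$-th direct image of $\Q_\ell$ on $S$ is the sum of a middle extension and a punctual sheaf, and the Leray spectral sequence degenerates. So the section $g^*\xi$ over $U$ extends to $S$ and lifts to a class $x$.

The class $\eta x$ is the image of the class with supports
\[
x|_{W_s}\cup\mathrm{cl}(W_s)=g^*\big(\xi_s\cup\mathrm{cl}(\mathcal X_s)\big)\in H^{2r+2}_{W_s}(W).
\]
The right-hand side is the class of the refined pullback of a cycle supported on $\mathcal X_s$. So $\eta x$ is algebraic. With $\gamma$ as in Lemma \ref{lem:eta}(ii), the class $y=\gamma\eta x$ is algebraic, and $\eta(x-y)=0$. Thus $y$ restricts to $g^*\xi$ on the geometric generic fiber.

The trace map $Rg_*\Q_\ell\to\Q_\ell$ is compatible with pushforward of cycles, and its composite with the unit is $\deg g$. So the algebraic class $g_*(y|_{W_U})$ restricts to $(\deg g)\,\xi$ on the geometric generic fiber of $f$. The last assertion follows by specialization.
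\end{proof}

\subsection{Completion of the proof}

\begin{theorem}\label{thm:main}
Assume $\Det(e)$ for infinitely many $e$. This holds under VHC over $\C$, and under the $p_0$-adic VHC over $W(\overline{\F}_{p_0})$ for any one prime $p_0$. Let $X$ be a variety over an algebraically closed field of characteristic $p>0$. Then $B(X)$ holds, and the K\"unneth projectors are induced by rational cycles, in $\ell$-adic cohomology for every $\ell\ne p$ and in crystalline cohomology.
\end{theorem}

\begin{proof}
The second sentence is Proposition \ref{prop:det}. By Lemma \ref{lem:criterion} it suffices to treat our fixed $\ell$. Every variety is defined over an algebraically closed field of finite transcendence degree over $\F$, and we argue by induction on this degree. Degree zero is Theorem \ref{thm:finite}.

Suppose that $B$ holds over $\Bbbk$, and let $X$ be defined over an algebraic closure of $\Bbbk(t)$. Spread $X$ and its polarization out to a smooth projective family $\mathcal X\to U$ over a curve. The inverses of $L^{d-j}$ on the fibers form a global section of the $2j$-th cohomology of $\mathcal X\times_U\mathcal X\to U$. It is algebraic on closed fibers, by the induction hypothesis and Lemma \ref{lem:criterion}. By Proposition \ref{prop:transport} it is algebraic on $X\times X$. Apply Lemma \ref{lem:criterion} again.
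\end{proof}

\section{Consequences in deformation theory and for the Tate conjecture}\label{sec:consequences}

\subsection{Algebraization of one-cycles}

\begin{proposition}\label{prop:threefolds}
Assume VHC over $\C$. Let $\Bbbk$ be perfect of characteristic $p$, and let $X$ be smooth and projective of relative dimension $d$ over $W(\Bbbk)$. If the crystalline class of a rational one-cycle $\xi$ on $X_1$ lies in $F^{d-1}$, then it is the class of a rational cycle on $X$. If $d\leq3$, the $p$-adic VHC holds for $X$.
\end{proposition}

\begin{proof}
We may assume that the fibers are geometrically connected and that $d\geq2$. Let $L$ be ample on $X$. By Theorem \ref{thm:main}, $\mathrm{cl}(\xi)=L^{d-2}\,\mathrm{cl}(D)$ for a rational divisor $D$ over $\overline\Bbbk$. After averaging its conjugates, we may assume that $D$ is defined over $\Bbbk$. The map $L^{d-2}$ on the de Rham cohomology of the generic fiber carries $F^1H^2$ isomorphically onto $F^{d-1}H^{2d-2}$. So $\mathrm{cl}(D)\in F^1$. By Berthelot and Ogus \cite[Theorem 3.8]{BeO83}, a multiple of $D$ lifts to a line bundle on $X$. This proves the first assertion.

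Now let $d\leq3$, and consider a Chern character on $X_1$ that satisfies the Hodge condition. Its component of degree two lifts by the theorem of Berthelot and Ogus. Its top component is a rational multiple of $L^d$. The only other component of positive degree was treated above. So each component is a rational multiple of a product of first Chern classes of line bundles on $X$. Such products are Chern characters of elements of $K_0(X)_\Q$.
\end{proof}

\subsection{The Tate conjecture in families}

\begin{proposition}\label{prop:tate}
Assume VHC over $\C$.
\begin{enumerate}[(i)]
\item Let $f:\mathcal X\to S$ be smooth and projective with connected fibers, where $S$ is a smooth connected scheme of finite type over an algebraically closed field of characteristic $p$. If a global section of $R^{2r}f_*\Q_\ell$ is algebraic on one geometric fiber, then it is algebraic on all of them.
\item Let $X$ be an abelian variety over a finitely generated field $K$ of characteristic $p$. Every Galois-invariant class in $H^{2r}(X_{\overline K},\Q_\ell(r))$ is a $\Q_\ell$-linear combination of classes of cycles on $X$.
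\end{enumerate}
\end{proposition}

\begin{proof}
(i) Algebraicity is unchanged by extensions of algebraically closed fields. So we may assume that the two fibers lie over closed points. Join them by a chain of curves, and apply Theorem \ref{thm:main} and Proposition \ref{prop:transport} to the normalizations.

(ii) Spread $X$ out to an abelian scheme over a smooth connected scheme over a finite field. The class extends to a global section, which is a Tate class at each closed point. VHC implies the Hodge conjecture for complex abelian varieties (\cite{Abd94}, \cite[\S6]{And96}). By Milne's theorem \cite{Mil99}, the section is therefore algebraic at closed points. By (i) it is algebraic on $X_{\overline K}$, and averaging gives cycles on $X$.
\end{proof}

\end{document}
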